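# Smooth actions of higher-rank lattices on tori: rigidity off a finite set

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a subgroup of finite index of $SL(n,\mathbb Z)$, $n\ge4$, act smoothly on a torus of any dimension, with strongly irreducible and hyperbolic action on homology. We prove that a subgroup of finite index has an invariant open set on which its action is smoothly conjugate to the linear action with finitely many points removed. We assume no Anosov element, invariant measure, periodic point or analyticity. We also show that such a representation cannot occur in the first homology of a manifold of smaller dimension.

### Abridged version

A lattice action on a torus with hyperbolic linear part usually has a continuous semiconjugacy $h$ to that linear part [BRW1]. The problem is to invert $h$ when no element is known to be Anosov. We first use commutators between root groups and stable manifolds to lift the translations of the torus to vector fields on Lyapunov leaves. This bounds the dimension and makes $h$ differentiable almost everywhere. A random walk then confines every degeneration of $h$ to finitely many periodic orbits. What remains is a punctured torus, like the one Zeghib [Z] obtained around a fixed point of an analytic action.

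Throughout, $G$ is a connected, linear, $\mathbb R$-split simple Lie group of rank at least $2$, and $\Gamma$ is a lattice in $G$. We fix an irreducible representation $\rho$ of $G$ on $V=\mathbb R^d$ with $\rho(\Gamma)\subset GL(d,\mathbb Z)$, and assume:

$$\text{no weight of }\rho\text{ is a real multiple of a root.}\tag{$*$}$$

For $G=SL(n,\mathbb R)$ this just says that $0$ is not a weight.

**Theorem 1.** *Let $\Gamma$ act by $C^\infty$ diffeomorphisms on a closed manifold $M$. Let $h:M\to T^d$ be continuous and onto, with $h\circ\gamma=\rho(\gamma)\circ h$ for all $\gamma\in\Gamma$.*

*i) $\dim M\ge d$.*

*ii) If $\dim M=d$, there is a finite invariant set $S\subset T^d$ such that $h:h^{-1}(T^d\setminus S)\to T^d\setminus S$ is a finite covering and a $C^\infty$ local diffeomorphism.*

Call a representation on $\mathbb Q^d$ *strongly irreducible* if every subgroup of finite index acts irreducibly. Call it *hyperbolic* if some element has no eigenvalue of modulus one.

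**Theorem 2.** *Let a subgroup of finite index of $SL(n,\mathbb Z)$, $n\ge4$, act by $C^\infty$ diffeomorphisms on $T^d$, with $d$ arbitrary. Suppose that the action on $H_1(T^d,\mathbb Q)$ is strongly irreducible and hyperbolic. Then a subgroup of finite index has an invariant open set $U$ on which its action is $C^\infty$-conjugate to the linear action on $T^d\setminus S$, with $S$ finite. The conjugacy extends to a continuous semiconjugacy on $T^d$, homotopic to the identity.*

**Theorem 3.** *Let such a group act by $C^\infty$ diffeomorphisms on a closed connected manifold $M$. Suppose that $H_1(M,\mathbb Q)$ has a strongly irreducible hyperbolic quotient of dimension $d$. Then $\dim M\ge d$. If $\dim M=d$, a subgroup of finite index has an invariant open set on which its action is $C^\infty$-conjugate to an affine action on finitely many punctured tori.*

Theorems 2 and 3 also hold for $n=3$ if the action lifts to the corresponding $\mathbb Z^d$-cover. The set $S$ cannot be dispensed with (§2).

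---

All actions below are $C^\infty$. The letters $C$ and $N$ denote constants that may change from line to line.

**1. The semiconjugacy and its suspension.** Fix a Riemannian metric on $M$. Let $\Delta(x,z)\in V$ be the increment of a lift of $h$ along a path from $x$ to $z$. The path will always be short or contained in a simply connected leaf.

No nonzero vector has a bounded $\Gamma$-orbit. By compactness, there is a finite subset of $\Gamma$ such that the norm of every vector is at least doubled by one of its elements. Let $\Lambda>2$ be a Lipschitz constant for these elements on $M$. Sufficiently short paths have increment at most $1$. Doubling an increment until it exceeds $1$ therefore gives

$$|\Delta(x,z)|\le C\,d(x,z)^\theta,\qquad \theta=\log2/\log\Lambda .\tag1$$

Put $X=(G\times M)/\Gamma$ and $Y=(G\times T^d)/\Gamma$. These are bundles over $G/\Gamma$ with left $G$-actions, and $h$ induces an equivariant map $X\to Y$. For two points of one fibre set $\Delta([g,p],[g,q])=\rho(g)\Delta(p,q)$. Then

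$$\Delta(gx,gz)=\rho(g)\Delta(x,z)\qquad(g\in G).\tag2$$

Trivialize both bundles over a Dirichlet fundamental domain. The word length of the return cocycle is integrable on this domain, and so is $\log\|\rho(\cdot)^{\pm1}\|$ ([LMR]; see [BRW2]). Hence the $C^p$ norms of the fibre maps, and the constant in (1) on the fibres, are *tempered*: they grow subexponentially along almost every orbit.

Let $A$ be a maximal connected split torus, which we identify with its Lie algebra. Let $e_\beta$ be the root vectors, and let $P$ be generated by $A$ and the positive root groups. Let $\mathcal M$ be the set of $P$-invariant probabilities on $X$ whose image in $Y$ is the Haar measure. It is nonempty, because $P$ is amenable and $h$ is onto. It contains the ergodic components of its elements. These are $A$-ergodic by the Mautner phenomenon.

Fix an ergodic $\mu\in\mathcal M$. The tangent bundle to the fibres has an Oseledets splitting $\bigoplus E^\psi$, where the $\psi$ are linear forms on $A$. For a weight $\chi$, let $E^{[\chi]}$ and $V^{[\chi]}$ be the sums of the Oseledets spaces and of the weight spaces indexed by the ray $\mathbb R_{>0}\chi$. We use four known facts.

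**(P1)** [BRW3, KS] Let $W^s_a(x)$ be the stable manifold of $a\in A$ in the fibre of $x$. For almost every $x$, the component through $x$ of a finite intersection $\bigcap W^s_{a_i}(x)$ is an immersed $C^\infty$ Euclidean space. It is tangent to the sum of the $E^\psi$ with all $\psi(a_i)<0$, and its local pieces have tempered $C^p$ bounds. Suppose that $b\in A$ contracts it and that $-\tau<0$ is not an exponent of $b$. Then the sets contracted by $b^n$ faster than $e^{-\tau n}$ form a $C^\infty$ foliation of the whole leaf, called a *fast foliation*. The coarse Lyapunov manifold $W^\chi(x)$, tangent to $E^{[\chi]}$, is such an intersection.

**(P2)** [KS] Let $\chi(a)<0$, and let $-w_1,\dots,-w_l$ be the exponents of $a$ on $E^{[\chi]}$. Give the variable $t_i$ the weight $w_i$, and let $\mathcal P_w$ be the space of polynomials of weighted degree at most $w$. Let $\mathcal G$ be the Lie group of polynomial diffeomorphisms of $\mathbb R^l$ preserving every $\mathcal P_w$. There are measurable $C^\infty$ charts $W^\chi(x)\simeq\mathbb R^l$, centred at $x$, in which $a$ acts by elements of $\mathcal G$ with tempered coefficients.

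Pull-back by these elements is block triangular. So, for every $\varepsilon>0$, the inverse of $(a^n)^*$ has norm $O(e^{(w+\varepsilon)n})$ on $\mathcal P_w$. On $\mathcal P_D/\mathcal P_w$, the map $(a^n)^*$ has norm $O(e^{-(w'-\varepsilon)n})$, where $w'$ is the next weighted degree after $w$.

**(P3)** [LY, BRW3] For $b\in A$ there is a measurable partition $\xi\le b^{-1}\xi$, subordinate to the fibrewise unstable manifolds, such that $H(b^{-1}\xi\mid\xi)$ is the entropy of $b$ relative to $G/\Gamma$. This entropy is finite.

**(P4)** [BRW2, Proposition 5.1] If a root is not a positive multiple of any $\psi$, then $\mu$ is invariant under its root group.

**2. Examples.** An irreducible representation of $SL(n,\mathbb R)$ satisfies $(*)$ exactly when the number of boxes of its Young diagram is not divisible by $n$. So, for fixed $n$, both $d$ and the multiplicities of the weights are unbounded.

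Holes occur for every $\rho$, by a construction that Fisher and Melnick [FM] gave for the standard representation. Let $\psi_t$ be the flow of a vector field on $[-2,\infty)$ that equals $r\partial_r$ for $r\ge-1/2$ and $(r+2)\partial_r$ near $-2$. Let $G$ act on $S^{d-1}\times[-2,\infty)$ by
$$g(e,r)=\big(\rho(g)e/|\rho(g)e|,\ \psi_{\log|\rho(g)e|}(r)\big),$$
and collapse $\{r=-2\}$ to a point. This smooth action has an invariant ball $\{r\le0\}$, outside which it is the linear action on $V\setminus\{0\}$. Replace the origin of $T^d$ by this ball. The result is an action of $\Gamma$ on a torus, with linear part $\rho$, that is not topologically transitive. The blow-ups of Katok and Lewis [KL] give examples of Theorem 1 ii) on other manifolds.

**3. Lyapunov leaves: from commutators to translations.** "Almost every $y$ in a leaf" refers to the conditional measures of $\mu$.

**Lemma 4.** *Let $a\in A$, and let $V^s$ be the subspace contracted by $\rho(a)$. For almost every $x$, the vectors $\Delta(x,y)$ span $V^s$ as $y$ ranges over any subset of full measure of $W^s_a(x)$.*

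*Proof.* Let $V_0(x)\subset V^s$ be the smallest subspace containing $\Delta(x,y)$ for almost every $y$. It is $A$-equivariant. Since $\rho(A)$ is diagonalizable over $\mathbb R$, recurrence and ergodicity show that it is a constant $A$-invariant subspace $V_0$. Let $J$ and $J_0$ be the logarithms of the Jacobians of $\rho(a)^{-1}$ on $V^s$ and on $V_0$. We must show that $J\le J_0$.

Put $b=a^{-q}$ with $q\ge1$, and take $\xi$ as in (P3). Let $\mathcal Q$ be the pull-back of a dyadic partition of $T^d$, and put $\mathcal Q_i^j=\bigvee_{l=i}^jb^{-l}\mathcal Q$. For every $p$,
$$nH(b^{-1}\xi\mid\xi)=H(b^{-n}\xi\mid\xi)\le H(\mathcal Q_{-p}^{n+p}\mid\xi)+nH(b^{-1}\xi\mid\xi\vee\mathcal Q_{-p}^{p}).$$
Let $\mathcal Y$ be the $\sigma$-algebra of $Y$. As $p\to\infty$ and $\mathcal Q$ is refined, the last entropy tends to $H(b^{-1}\xi\mid\xi\vee\mathcal Y)$. Since $\xi$ is increasing, this is at most the entropy of $b$ relative to $Y$. The entropy of $b$ on $Y$ relative to $G/\Gamma$ is $qJ$. So (P3) and the Abramov–Rokhlin formula give
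$$qJ\le\sup_{\mathcal Q}\ \limsup_n\ \tfrac1nH(\mathcal Q_0^n\mid\xi).$$

Up to a null set, the image under $h$ of an atom of $\xi$ lifts to a bounded part of an affine subspace. Its direction is $\rho(g)^{-1}V_0$, where $g$ is the base point in the fundamental domain. Let $g'$ be the next base point. The part of this subspace lying in one dyadic cube is carried by $b$ into at most $Ce^{qJ_0}(\|\rho(g)\|\,\|\rho(g')^{-1}\|)^d$ cubes. Counting itineraries and applying Birkhoff's theorem bounds the right-hand side by $qJ_0+C'$, with $C'$ independent of $q$ and $\mathcal Q$. Let $q\to\infty$. ◊

**Lemma 5.** *Use the charts (P2) at two typical points $x,y$. Let $F$ be a local diffeomorphism from a ball around $x$ in $W^\chi(x)$ into $W^\chi(y)$. Suppose that, for infinitely many $n$, $a^nF=F_na^n$, where the $F_n$ are bounded in every $C^p$ on a fixed ball around $0$. Then $F\in\mathcal G$.*

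*Proof.* We have $t_i\circ F=u_n\circ a^n$, where $u_n=t_i\circ a^{-n}\circ F_n$ has $C^p$ norm $O(e^{(w_i+\varepsilon)n})$. Write $u_n$ as its Taylor polynomial of degree less than $p$ plus a remainder. For $p$ large, the remainder composed with $a^n$ tends to $0$. By (P2), the Taylor polynomial composed with $a^n$ tends to $0$ modulo $\mathcal P_{w_i}$. Hence $t_i\circ F\in\mathcal P_{w_i}$. Such a map is block triangular with affine diagonal blocks. These blocks are invertible because $F$ is a local diffeomorphism. ◊

By (2), $f_x=\Delta(x,\cdot)$ maps $W^\chi(x)$ into $V^{[\chi]}$. At this stage it is only known to be Hölder continuous.

**Proposition 6.** *Let $\chi$ be a weight, and let $\beta$ be a root whose root group preserves $\mu$. For almost every $x$ and every $v\in V^{[\chi]}\cap e_\beta V$, there is a smooth vector field $Z$ on $W^\chi(x)$ with $Zf_x=v$ in the sense of distributions.*

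*Proof.* Write $W=W^\chi$ and $u=\exp e_\beta$. Let $\pi:V\to V^{[\chi]}$ be the projection along the other weight spaces.

*Step 1: two fast foliations.* By $(*)$, we can choose $a$ with $\beta(a)=0$ and $\chi(a)<0$. We can also choose $a_0\in\ker\chi$ with $\beta(a_0)<0$, on which only the exponents proportional to $\chi$ vanish. For large $T$ put
$$a_\pm=a\pm Ta_0,\qquad L=W^s_a,\qquad L^\pm=L\cap W^s_{a_\pm}.$$
The tangent spaces of $L^\pm$ and $L$ are of the form $E^{[\chi]}\oplus F^\pm$ and $E^{[\chi]}\oplus F^+\oplus F^-$.

The exponents of $a_\pm$ on $E^{[\chi]}$ and on $V^{[\chi]}$ do not depend on $T$. Those on $F^\pm$ tend to $-\infty$ with $T$. So $F^\pm$ is tangent to a fast foliation $\mathcal F^\pm$ of $L^\pm$, transverse to $W$. By (1) and (2), for $T$ large,

$$\pi\Delta(z,z')=0\quad\text{whenever }z,z'\text{ lie on one leaf of }\mathcal F^+\text{ or }\mathcal F^-.\tag3$$

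*Step 2: two holonomies.* The element $u$ commutes with $a$, and $a_+^nua_+^{-n}\to1$. So $u$ maps $L^+(x)$ to $L^+(ux)$ and preserves $\mathcal F^+$. Applying $u$ and then projecting along $\mathcal F^+$ gives a local diffeomorphism $J_x:W(x)\to W(ux)$. These maps commute with $a$. Since $\pi\rho(u)$ is the identity on $V^{[\chi]}$, (3) gives

$$f_{ux}\circ J_x=f_x.\tag4$$

Choose compact sets $K$, of measure tending to $1$, on which all these objects have uniform size and vary continuously in the $C^\infty$ topology. This includes the maps $J_x$ and the charts (P2), and we require it both at $x$ and at $ux$. For almost every $x$ and almost every $y\in L(x)$, some $K$ is visited by both $a$-orbits with frequency greater than $1/2$. There are then infinitely many $n$ with $x_n=a^nx\in K$ and $y_n=a^ny\in K$. Replacing $(x,y)$ by such an iterate, assume that $x,y\in K$ are close in their leaf.

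The submanifolds $L^-(x)$ and $L^+(y)$ meet transversally in $L(x)$, along a submanifold close to $W(x)$. Project it along $\mathcal F^-$ to $W(x)$, and along $\mathcal F^+$ to $W(y)$. This defines a local diffeomorphism $H_{x,y}:W(x)\to W(y)$. By (3),

$$f_y\circ H_{x,y}=f_x-\pi\Delta(x,y).\tag5$$

In the charts, $H_{x,y}$ tends to the identity as $x$ and $y$ approach each other in $K$.

The plaques used in this construction are contracted by $a$. So $a^nH_{x,y}=H_{x_n,y_n}a^n$ at all large common return times. Lemma 5 shows that $H_{x,y}\in\mathcal G$. The same holds for $H_{ux,uy}$, $J_x$ and $J_y$. Every point of $W(x)$ is eventually carried by $a^n$ into the fixed ball around $x_n$, so (4) and (5) hold on the entire leaves.

*Step 3: comparison.* Put
$$g_{x,y}=H_{x,y}^{-1}\,J_y^{-1}\,H_{ux,uy}\,J_x\in\mathcal G.$$
By (2), (4) and (5),
$$f_x\circ g_{x,y}=f_x-\pi(\rho(u)-1)\Delta(x,y).$$

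Let $\Sigma(x)$ be the group of $g\in\mathcal G$ for which $f_x\circ g-f_x$ is constant. It is closed because $f_x$ is continuous, so it is a Lie group. The constant is a continuous homomorphism on it. When choosing $K$, we may also require that, in one fixed neighbourhood of the identity, $\Sigma(x')\subset\exp\operatorname{Lie}\Sigma(x')$ for all $x'\in K$.

Along common return times, $g_{x_n,y_n}$ tends to the identity. So eventually $g_{x_n,y_n}=\exp Z_n$ with $Z_n\in\operatorname{Lie}\Sigma(x_n)$, and
$$Z_nf_{x_n}=-\pi(\rho(u)-1)\Delta(x_n,y_n).$$
Both $\pi$ and $\rho(u)$ commute with $\rho(a)$. Pulling $-Z_n$ back by $a^n$ gives a field $Z$ on $W(x)$ with $Zf_x=\pi(\rho(u)-1)\Delta(x,y)$.

The constants of the form $Zf_x$ form a vector space. By Lemma 4, it contains $\pi(\rho(u)-1)V^s$. If $\chi'$ is a weight on the ray of $\chi$, then $V^{\chi'-\beta}\subset V^s$. On this weight space $\pi(\rho(u)-1)=e_\beta$, because $\beta$ is not proportional to $\chi$. ◊

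**4. Dimension $\le d$.** From now until the end of §6, assume that $\dim M\le d$.

**Proposition 7.** *The measure $\mu$ is $G$-invariant, and $\dim M=d$. For almost every $x$, each $f_x:W^\chi(x)\to V^{[\chi]}$ is a $C^\infty$ local diffeomorphism at $x$. The exponents of $\mu$ are the weights of $\rho$, with their multiplicities.*

*Proof.* If $Zf_x=v$, then $f_x\circ\exp(tZ)=f_x+tv$ for small $t$. In particular, $Z(x)=0$ forces $v=0$. So fields with independent constants are independent at $x$.

The subspace $\sum_{\beta>0}e_\beta V$ has codimension one in $V$, since the lowest weight is simple. Proposition 6 therefore gives $\sum_\chi\dim E^{[\chi]}\ge d-1$, where the sum is over the rays of weights. By $(*)$, at most one dimension is left for exponents proportional to roots. By (P4), $\mu$ is invariant under all root groups but possibly one. Every root is a sum of two other roots, so $\mu$ is $G$-invariant.

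Now Proposition 6 applies to all roots, and $\sum_\beta e_\beta V=V$. Thus $\dim E^{[\chi]}\ge\dim V^{[\chi]}$ for every $\chi$. Summing shows that $\dim M=d$ and that all these inequalities are equalities. Composing the flows of fields whose constants form a basis of $V^{[\chi]}$ gives a smooth local inverse of $f_x$. Finally, the derivatives of the $f_x$ conjugate the derivative cocycle of $A$ measurably to $\rho|_A$. This identifies the exponents. ◊

This proves Theorem 1 i). Since $\mu$ is $G$-invariant, it is the suspension of a $\Gamma$-invariant probability $\mu_M$ on $M$.

**Proposition 8.** *There is $\kappa>0$, independent of $\mu$, such that at $\mu_M$-almost every $x$ the map $h$ has an invertible derivative and*
$$\Delta(x,\exp_x\zeta)=D_xh\,\zeta+O(|\zeta|^{1+\kappa}).$$

*Proof.* We first work in $X$. Take $a$ in the open positive chamber. Let $\chi$ be the value at $a$ of the highest weight, and let $\ell$ be the corresponding coordinate on $V$. Choose $c>0$ so that the other weights are at most $\chi-2c$ at $a$. Put $\delta=c\theta/2$ and take $\varepsilon\ll\delta$.

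The strong unstable curve of $a$ through $x$ lies in a coarse Lyapunov manifold. So $\ell\Delta(x,\cdot)$ is smooth on it near $x$. Use Pesin charts $(s,t)\in\mathbb R\times\mathbb R^{d-1}$ at $x_j=a^jx$ in which this curve is $\{t=0\}$. In these charts $a$ has the form $(\alpha_js,B_jt)+R_j(s,t)$, where
$$e^{\chi-\varepsilon}\le|\alpha_j|\le e^{\chi+\varepsilon},\qquad\|B_j\|\le e^{\chi-2c+\varepsilon}.$$
The term $R_j$ vanishes to second order and has $C^2$ norm $O(e^{\varepsilon j})$. Its second component vanishes on $\{t=0\}$.

Consider a set on which the charts, the Hölder constant, and the $C^2$ norm of $\ell\Delta$ on a fixed arc of the curve are bounded. Choose it so that the orbit of $x$ visits it with positive frequency. Let $z$ be a point of the fibre at a small distance $\varrho$ from $x$. There is then a visiting time $n$ with
$$e^{-(\delta+\varepsilon)n}\le\varrho e^{\chi n}\le e^{-\delta n}.$$
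Write $a^jz=(s_j,t_j)$. By induction, $|(s_j,t_j)|=O(\varrho e^{(\chi+2\varepsilon)j})$ for $j\le n$, so these points stay in the charts. Moreover
$$|t_n|=O(e^{-cn}),\qquad s_n=\alpha_{n-1}\cdots\alpha_0s_0+O\big(e^{C\varepsilon n}(\varrho e^{\chi n})^2\big).$$

Let $D_j$ be the derivative of $\ell\Delta(x_j,\cdot)$ along the curve at $x_j$. Then $D_n\alpha_{n-1}\cdots\alpha_0=e^{\chi n}D_0$, and
$$e^{\chi n}\ell\Delta(x,z)=\ell\Delta(x_n,a^nz)=D_ns_n+O(s_n^2)+O(|t_n|^\theta).$$
Hence $\ell\Delta(x,z)=D_0s_0+O(\varrho e^{-\delta n/2})=D_0s_0+O(\varrho^{1+\kappa})$.

By Fubini, at $\mu_M$-almost every point of $M$ the function $\ell\circ\rho(g)\circ\Delta$ has such an expansion for almost every $g\in G$. These linear forms span $V^*$, by irreducibility. This gives the expansion of $h$. Its derivative is invertible by Proposition 7. ◊

Call such points of $M$ *regular*. Let $m$ be the Haar measure of $T^d$.

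**Corollary 9.** *There is an integer $k$ such that $m$-almost every fibre of $h$ consists of $k$ regular points.*

*Proof.* The non-isolated points of the fibres form an invariant Borel set that meets each fibre in a compact set. Suppose that it meets the fibres over a set of positive measure. By ergodicity it then meets almost all of them. By amenability, its suspension carries an element of $\mathcal M$, and hence an ergodic one. This is impossible, because a regular point is isolated in its fibre.

So almost every fibre is finite, of constant cardinality $k$. The normalized counting measures on the fibres, integrated against $m$, give a $\Gamma$-invariant probability $\mu_0$ on $M$. Its suspension lies in $\mathcal M$, so $\mu_0$-almost every point is regular. ◊

At regular points put $\sigma(x)=(D_xh)^{-1}$. Then

$$D_x\gamma\circ\sigma(x)=\sigma(\gamma x)\circ\rho(\gamma).\tag6$$

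**5. Covering: from almost everywhere to an open set.** Let $\nu$ be a symmetric probability on $\Gamma$ whose support is finite and generates $\Gamma$. Let $\omega=(g_n)_{n\in\mathbb Z}$ be independent with law $\nu$. Put $\gamma_n=g_n\cdots g_1$ and $\gamma_{j,n}=\gamma_n\gamma_j^{-1}$. The group $\rho(\Gamma)$ is Zariski dense in $\rho(G)$, so it is strongly irreducible and proximal. We use the following facts.

**(R1)** [BQ2] In each nontrivial irreducible representation of $G$, every nonzero vector grows under $\gamma_n$ at one positive exponential rate. This holds almost surely, and in the mean uniformly in the unit vector. Let $\lambda$ be the rate for $V$.

**(R2)** [BQ2] The smallest exponent of $\rho(\gamma_n)$ is $-\lambda$, and it is simple. Let $v(\omega)$ be a unit vector of its Oseledets line; it depends only on $g_1,g_2,\dots$. Its law $\eta$ gives no mass to hyperplanes. Since $v(\omega)$ is independent of the past, almost surely
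$$\Theta(\omega)=\sup_{j\ge0}\frac{\|\rho(g_0\cdots g_{-j})^{-1}\|}{|\rho(g_0\cdots g_{-j})^{-1}v(\omega)|}<\infty.$$

**(R3)** [BQ1] An ergodic stationary probability on $T^d$ is either $m$ or the uniform measure on a finite orbit. The uniform measures on distinct finite orbits converge to $m$. Every proper closed invariant set is finite.

For a nonempty finite invariant set $S$, put $r(y)=\min(1,\operatorname{dist}(y,S))$. We use the same letter for $r$ on any space that maps to $T^d$.

**(R4)** [EM, BQ1] For some $s>0$, $\mathbb E\,r(\gamma_ny)^{-s}\le C\,r(y)^{-s}$ for all $n$.

The *mean* of a cocycle for a stationary measure is its integral against $\nu$ and that measure. A bounded cocycle that is a measurable coboundary has mean zero.

**Lemma 10.** *Let $Z$ be a compact metric $\Gamma$-space with a continuous equivariant map to $T^d$. Let $c$ be a continuous real cocycle on $Z$ with positive mean for every stationary probability over $m$. Then, for every large enough finite invariant set $S$, every large $N$, and every $n$ large in terms of these,*
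$$\mathbb E\big[c(\gamma_n,z)+N\log r(\gamma_nz)-N\log r(z)\big]\ge1\qquad\text{whenever }r(z)>0.$$

*Proof.* Only finitely many finite orbits lie under a stationary probability with nonpositive mean. Otherwise, by (R3), a limit would be such a probability over $m$. Let $S$ contain these orbits.

Blow up each point of $S$ to a sphere, and pull $Z$ back to the blown-up torus. The increment of $\log r$ extends to a continuous cocycle on this compact space. Its mean is $\lambda$ for stationary measures over the spheres, and $0$ for those over their complement. So, for $N$ large, the cocycle in brackets has positive mean for every stationary probability. If the inequality failed for arbitrarily large $n$, a limit of Cesàro averages would contradict this. ◊

A stationary probability on $M$ over $m$ is at most $k\mu_0$. So (6) holds almost everywhere for it. It follows that the cocycle $\log(|D\gamma\,\zeta|/|\zeta|)$ on the sphere bundle of $M$ has mean $\lambda$ for every stationary probability over $m$.

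**Proposition 11.** *Outside a finite invariant set $S$, the map $h$ is a $k$-sheeted covering.*

*Proof.* Blow up the diagonal of $M\times M$ to the sphere bundle of $M$. The increment of $\log d(x,x')$ extends continuously to the resulting space $B$. Consider the tuples of $k+1$ distinct points in one fibre of $h$, and let $Z$ be their closure in $\prod_{i<j}B$. Let $c$ be the increment of $\sum_{i<j}\log d(x_i,x_j)$.

Take a stationary probability on $Z$ over $m$. Almost surely, at least one pair lies in the sphere bundle, by Corollary 9. Such pairs contribute $\lambda$ to the mean, and the others contribute $0$. So Lemma 10 applies. On tuples of distinct points with $r>0$, the function $\sum\log d(x_i,x_j)+N\log r$ gains at least $1$ on average every $n$ steps. It is bounded above, so there are no such tuples. Thus, off a finite set, the fibres have at most $k$ points.

Let $y_0$ lie off this set and have $k$ regular preimages. The local degree of $h$ at each of them is $\pm1$. So $k$ disjoint neighbourhoods of these points each map onto a set containing a small ball around $y_0$. Each contains exactly one preimage of every point of that ball. Hence the ball is evenly covered, with $k$ sheets. The points having such a neighbourhood form a nonempty open invariant set. Its complement is finite, by (R3). ◊

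**6. Smoothness.** We enlarge $S$ when Lemma 10 requires it, and put $M_S=h^{-1}(T^d\setminus S)$. On $M_S$, the measure $\mu_0$ is the normalized lift of $m$, so it has full support there. For $|w|<r(x)$, let $x+w$ be the endpoint of the lift of the segment from $h(x)$ to $h(x)+w$.

**Lemma 12.** *There are $C$, $N$ and $\theta'>0$ such that:*

*a) $d(x,x+w)\le C|w|^{\theta'}r(x)^{-N}$ whenever $|w|<r(x)$;*

*b) $\|\sigma(x)^{\pm1}\|\le Cr(x)^{-N}$ for $\mu_0$-almost every $x$.*

*Proof.* a) Put $F(x,w)=\log d(x,x+w)+N\log r(x)$. Take $N$ and $n$ large in Lemma 10 for the sphere bundle. We claim that, for some $\delta_1>0$, the expected increase of $F$ in $n$ steps is at least $1/2$ whenever $0<|w|\le\delta_1r(x)$.

If $r(x)$ is small, $\log r$ gains at least $\lambda n/2$ on average, by (R1). The term $\log d$ loses at most $Cn$, and we take $N\lambda/2>C+1$. If $r(x)$ is not small, uniform continuity makes $d(x,x+w)$ small, and Lemma 10 gives the claim.

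So we can increase $F$ by $1/2$ repeatedly, using words of length $n$, until $|w|>\delta_1r$. Let $F_0$ be the initial value. Since $F$ is bounded above, this takes at most $C-2F_0$ rounds. At the end, $r^N\ge e^{F_0}/\operatorname{diam}M$. Each round multiplies $|w|$ by a bounded factor. Hence the initial $w$ satisfies $e^{F_0}\le C|w|^{\theta'}$, which is a). If $|w|>\delta_1r(x)$ from the start, a) is trivial.

b) Put $s(x)=\log|\det\sigma(x)|$. We first bound the distortion of $\sigma$, and then $s$.

*Distortion.* Let $Z$ be the bundle over $M$ of nonzero singular linear maps $\tau:V\to T_xM$, up to scale. Let $\Gamma$ act by $\gamma\cdot\tau=D_x\gamma\circ\tau\circ\rho(\gamma)^{-1}$, and put
$$c(\gamma,\tau)=\log\frac{\|\gamma\cdot\tau\|}{\|\tau\|}-\frac1d\log|\det D_x\gamma|.$$
Over $m$, (6) identifies $c$, up to a coboundary, with the logarithmic growth of the norm under conjugation in $\operatorname{End}V$. A nonzero singular matrix is not scalar. So it has a component in a nontrivial irreducible summand, and it grows by (R1). Thus Lemma 10 applies.

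By continuity, the inequality of Lemma 10 holds, with $1/2$ in place of $1$, for maps close to singular ones. Put $F=\log\|\sigma\|-s/d+N\log r$. Since $\log r\le0$, there is $R$ such that $F$ gains at least $1/2$ on average wherever $F\ge R$. The expected increment of $\max(F-R,0)$ is then nonnegative everywhere, and at least $1/2$ on $\{F\ge R\}$. It is bounded and integrates to zero. So $F<R$ almost everywhere, that is,

$$\|\sigma\|\le Ce^{s/d}r^{-N}.\tag7$$

*Determinant.* Write $x_n=\gamma_nx$ and $v_n=\rho(\gamma_n)v(\omega)$. For $\varepsilon<\lambda/2$, consider the event that, for all $0\le j\le n$,

$$r(x_n)\ge C_1^{-1}e^{-\varepsilon n},\qquad |v_n|\le C_1e^{-(\lambda-\varepsilon)n},\qquad\|\rho(\gamma_{j,n})^{-1}\|\le C_1e^{(n-j)\lambda+\varepsilon n}.\tag8$$

By (R4), Markov's inequality and Oseledets' theorem, its probability tends to $1$ as $C_1\to\infty$. The convergence is uniform for $x$ in compact subsets of $M_S$.

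On this event let $|t|\le\delta=1/(4C_1^2)$, and put $x'=x+tv(\omega)$. Then $\gamma_nx'=x_n+tv_n$. For $\varepsilon$ small, a) shows that $\sum_nd(x_n,\gamma_nx')\le C$. By (6), the differences $s(x)-s(x')$ and $s(x_n)-s(\gamma_nx')$ differ by at most a constant times this sum.

For fixed $t$, both $(x,\omega)$ and $(x',\omega)$ are almost surely typical, because translations preserve $\mu_0$ locally. So both orbits visit, with frequency greater than $1/2$, a compact set on which $s$ is continuous. Along common visits the second difference tends to $0$. Therefore $|s(x+tv(\omega))-s(x)|\le C$ almost everywhere on the event (8).

Apply this $d$ times in succession, with independent $t_i$ uniform in a small interval and independent directions $v^i$ of law $\eta$. Put $w=\sum t_iv^i$. For almost every $x$ in a given compact subset of $M_S$, we get $|s(x+w)-s(x)|\le C$ with probability at least $1/2$. The law of $w$ is absolutely continuous, by (R2). So the probability that $|s(x+w)|>R$ tends to $0$ as $R\to\infty$, uniformly in $x$. Hence $s$ is essentially bounded on compact subsets of $M_S$.

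Near $S$, the doubling elements of §1 carry any point into a fixed compact set in $O(\log 1/r)$ steps. Each step changes $s$ by a bounded amount. So $e^{|s|}\le Cr^{-N}$. With (7) and $\|\sigma^{-1}\|\le\|\sigma\|^{d-1}e^{-s}$, this proves b). ◊

By (6), b) and continuity, we have at *every* $z\in M_S$

$$\|(D_z\gamma)^{-1}\|\le C\,r(z)^{-N}r(\gamma z)^{-N}\|\rho(\gamma)^{-1}\|.\tag9$$

**Lemma 13.** *Given $p\ge1$, $\varepsilon_0>0$ and a compact set $K\subset M_S$, there are $C$ and $\delta>0$ with the following property. For almost every $x\in K$, and for a set of $v$ of $\eta$-measure at least $1-\varepsilon_0$, the curve $t\mapsto x+tv$ has $C^p$ norm at most $C$ on $[-\delta,\delta]$.*

*Proof.* Take $\varepsilon$ small in terms of $p$. Take $C_1$ so that (8) has probability at least $1-\varepsilon_0$, and let $\delta=1/(4C_1^2)$. Fix a typical $(x,\omega)$ satisfying (8).

By ergodicity of the random walk on $T^d$, there is a constant $C_0$, independent of $(x,\omega)$, and a set of times $n$ of positive frequency at which
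$$r(x_n)\ge1/C_0,\qquad\|\rho(\gamma_{j,n})^{-1}\|\le C_0|v_j|/|v_n|\quad(0\le j\le n).$$
The second inequality holds when $\Theta\le C_0$ at the shifted sequence. Along infinitely many of these times, the remainder estimate of Proposition 8 is also uniform at $x_n$. For such an $n$ put
$$c_j(t)=\gamma_{j,n}^{-1}\exp_{x_n}\big(t\,\sigma(x_n)v_n\big),\qquad0\le j\le n,\quad|t|\le\delta.$$
By Proposition 8,
$$\Delta(x_j,c_j(t))=tv_j+O\big(|v_j|\,|v_n|^\kappa\big).$$
So $r\ge r(x_j)/2$ along $c_j$ for $n$ large, and $c_0(t)\to x+tv$ uniformly as $n\to\infty$. By the Arzelà–Ascoli theorem, it suffices to bound $c_0$ in $C^{p+1}$.

Write $c_j^{(q)}$ for the $q$-th covariant derivative in $t$. We claim that, for $q\le p+1$,
$$|c_j^{(q)}|\le C\,e^{-q\lambda j+N_q\varepsilon j},$$
where $N_q$ depends only on $q$ and $N$, and $C$ is independent of $x$, $\omega$ and $n$.

For $q=1$, we have $|c_n'|\le C|v_n|$, and (9) gives $|c_j'|\le Cr(x_j)^{-N}|v_j|$. The claim follows from (8).

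For $q\ge2$, the chain rule gives $c_{i+1}^{(q)}=Dg_{i+1}\,c_i^{(q)}+Q_i$. Here $Q_i$ is a sum of bounded multilinear expressions in derivatives of $c_i$ of orders less than $q$ adding up to $q$. Since $c_n$ is a geodesic, $c_n^{(q)}=0$. Hence
$$c_j^{(q)}=-\sum_{i=j}^{n-1}(D\gamma_{j,i+1})^{-1}Q_i.$$
By (8), (9) and induction, the $i$-th term is at most $Ce^{(i-j)\lambda-q\lambda i+N_q\varepsilon i}$, for a suitable $N_q$. When $N_q\varepsilon<\lambda/2$, the sum is dominated by its first term. ◊

*End of the proof of Theorem 1.* Embed $M$ in a Euclidean space. Let $\varphi$ be a continuous local inverse of $h$ on a ball whose closure avoids $S$. We show that $\varphi$ is $C^{p-1}$ for every $p$. Call a direction *good* at a point if it satisfies the conclusion of Lemma 13 there.

By (R2), there is $c>0$ such that $d$ independent directions $v^1,\dots,v^d$ satisfy $|\det|\ge c$ with probability at least $1/2$. Condition on this event. Given a small ball $B(y,\varrho)$, use these directions as coordinate axes at $y$. In each coordinate choose $p$ nodes, independently and uniformly in $p$ separated intervals of size comparable to $\varrho$. Let $\Pi_i$ be polynomial interpolation at these nodes in the $i$-th variable. Then $Q=\Pi_1\cdots\Pi_d\varphi$ is a polynomial of bounded degree, and
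$$\varphi-Q=\sum_i\Pi_1\cdots\Pi_{i-1}(\varphi-\Pi_i\varphi).$$

At a point $z\in B(y,\varrho)$, the $i$-th term is $O(\varrho^p)$ provided that $v^i$ is good at $p^{i-1}$ auxiliary points. These are obtained from $z$ by replacing its first $i-1$ coordinates with nodes. For $z$ uniform in the ball, and given the directions, each auxiliary point has density $O(\varrho^{-d})$ on a ball of radius $O(\varrho)$. So the probability that some required direction is not good is at most $C'\varepsilon_0$, where $C'$ depends only on $d$, $p$ and $c$.

Take $\varepsilon_0$ small. Some choice of directions and nodes then gives a polynomial $Q_{y,\varrho}$ with $|\varphi-Q_{y,\varrho}|\le C\varrho^p$ on all but a fraction $2^{-d-2}$ of $B(y,\varrho)$.

If $B(y',\varrho/2)\subset B(y,\varrho)$, the two corresponding polynomials differ by $O(\varrho^p)$ on half of the smaller ball. By the Remez inequality, they do so on all of it. By continuity, $\varphi(y')=\lim_{\varrho\to0}Q_{y',\varrho}(y')$. Summing over dyadic radii gives $|\varphi-Q_{y,\varrho}|\le C\varrho^p$ everywhere on $B(y,\varrho/2)$. By Campanato's criterion [C], $\varphi$ is $C^{p-1}$.

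So $\varphi$ is $C^\infty$. Its derivative equals $\sigma\circ\varphi$ almost everywhere. By Lemma 12 b), it is therefore invertible everywhere. ◊

**7. First application: actions on tori.** The semiconjugacy is due to Brown, Rodriguez Hertz and Wang [BRW1]. Under $(*)$ their argument is short, and we include it in the form we need.

**Lemma 14.** *Let $\Gamma$ act on a closed connected manifold $M$, and let $H_1(M,\mathbb Z)\to\mathbb Z^d$ be a $\rho$-equivariant surjection. Suppose that the action lifts to the associated cover $\tilde M$. Then the surjection is induced by a continuous equivariant map $h$ of $M$ onto $T^d$.*

*Proof.* Let $\mathcal A$ be the affine space of continuous maps $\tilde M\to V$ that commute with $\mathbb Z^d$. The group $\Gamma$ acts on it by $\gamma\cdot f=\rho(\gamma)\circ f\circ\gamma^{-1}$, and we seek a fixed point. Consider the measurable maps $F:G\to\mathcal A$ with $F(g\gamma)=\gamma^{-1}\cdot F(g)$. The group $G$ acts on them by left translation.

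Suppose that $F$ and $F'$ are both $a$-invariant. Then $\phi(g)=\rho(g)(F(g)-F'(g))$ satisfies $\phi(ag)=\rho(a)\phi(g)$. The sup norms of its weight components are functions on $G/\Gamma$. By recurrence, the $\chi$-component vanishes if $\chi(a)\ne0$.

Take $a$ on which no weight vanishes, and $F_0$ constant on the fundamental domain. Put $\Psi(g)=\rho(g)(F_0(ag)-F_0(g))$; the positive part of the logarithm of its norm is integrable. Solve $\phi(g)-\rho(a)^{-1}\phi(ag)=\Psi(g)$ by a geometric series in each weight component. Then $F(g)=F_0(g)+\rho(g)^{-1}\phi(g)$ is $a$-invariant. By uniqueness it is $A$-invariant.

If $u$ lies in the root group of $\beta$, both $F$ and $uF$ are invariant under $\ker\beta$. By $(*)$, no weight vanishes on $\ker\beta$, so $uF=F$. Thus $F$ is $G$-invariant, and its constant value is the required fixed point. The image of $h$ is infinite, closed and invariant. By (R3) it is $T^d$. ◊

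Now let $\Gamma$ have finite index in $SL(n,\mathbb Z)$, with a strongly irreducible hyperbolic representation on $\mathbb Q^d$. By Margulis' superrigidity theorem [M], after passing to finite index it extends to a rational representation of $SL_n$. This representation is absolutely irreducible, because $SL_n$ is split. It has no zero weight, since otherwise every element would have the eigenvalue $1$. If a weight were $c\beta$ for a root $\beta$, pairing with an adjacent coroot would give $c\in\mathbb Z$, and then $0$ would be a weight. So $(*)$ holds.

The obstruction to lifting the action lies in $H^2(\Gamma,\mathbb Z^d)$. Li and Sun [LS] proved that $H^j(\Gamma,V)=0$ for $j<n-1$. For $n\ge4$ the obstruction is therefore torsion. It is then the Bockstein of a class with finite coefficients, so it vanishes on a subgroup of finite index. Lemma 14 and Theorem 1 apply to that subgroup.

*Proof of Theorem 2.* The map $h$ is homotopic to the identity, and $U=h^{-1}(T^d\setminus S)$ is a finite covering of $T^d\setminus S$. It remains to show that $k=1$.

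Since $d\ge3$, each component $U_i$ of $U$ is a finite covering torus of $T^d$ with finitely many points removed. Represent a basis of the first cohomology of this torus by closed forms that vanish near the punctures, and extend them by zero. This gives $d$ classes on the original torus with nonzero product. So they form a basis of its first cohomology. Classes coming from two different components would have zero product, which is impossible in an exterior algebra.

So $U$ is connected, and all preimages of a point have the same local degree. Hence $k=|\deg h|=1$. ◊

In particular, such an action has infinitely many finite orbits. If it is topologically transitive, $U$ is dense.

Zeghib [Z] obtained punctured tori from a fixed point of an analytic action. He suggested that rigidity on $T^n$ should need neither hyperbolicity nor an invariant volume. For the standard representation, Katok and Rodriguez Hertz [KR] proved an open-set conjugacy for analytic actions with a large invariant measure. Such a measure is supplied by [KK] and [BRW1]. In dimension $n$, Brown and Lee [BL] treated actions of positive entropy measurably, and Rodriguez Hertz and Wang [RW1] classified analytic actions.

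In arbitrary dimension, smooth conjugacy was known in the presence of an Anosov element [BRW1]. An open homogeneous model is known for analytic actions preserving an ergodic volume [RW2]; that paper also describes an extension to all invariant measures of analytic actions. Theorem 2 needs none of these hypotheses, but it does restrict the action on homology.

Several ideas above come from earlier work. Studying $h$ along Lyapunov leaves of measures over Haar measure is the method of Kalinin and Katok [KK]. Proposition 6 is a nonlinear relative of the commutator argument of Einsiedler and Katok [EK]. The drift functions follow [EM, BQ1]. The interpolation argument follows Journé [J] and de la Llave [L].

**8. Second application: actions on homology.**

*Proof of Theorem 3.* The image of $H_1(M,\mathbb Z)$ in the given quotient is an invariant lattice $\mathbb Z^d$. By §7, a subgroup of finite index has an equivariant map of $M$ onto $T^d$. Theorem 1 i) gives $\dim M\ge d$. In the case of equality, Theorem 1 ii) gives a smooth finite covering of $T^d\setminus S$. This covering is a finite union of punctured tori, and lifts of linear maps to these tori are affine. ◊

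For example, suppose that a subgroup of finite index of $SL(4,\mathbb Z)$ acts on $M$ and that $\operatorname{Sym}^5\mathbb Q^4$ is a quotient of $H_1(M,\mathbb Q)$. Then $\dim M\ge56$, and $T^{56}$ shows that this is sharp. Zimmer's conjecture gives only $\dim M\ge3$ here.

We do not treat reducible representations, for which $S$ should be a finite union of subtori, or representations with a zero weight. For analytic actions, the conjugacy obtained here is only shown to be $C^\infty$.
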